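\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=2.5cm,vmargin=2.5cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\pp}{\partial}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cG}{\mathcal G}
\newcommand{\DD}{\mathbb D}
\newcommand{\LL}{\mathbb L}
\newcommand{\jx}{\langle x\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\im}{Im}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}
\title[Failure of soliton resolution for Yang--Mills fields]{Failure of fixed-profile soliton resolution for the energy critical Yang--Mills equation in $\R^{1+4}$}
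\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study forward global solutions of the $SU(2)$ Yang--Mills equation
\[
D^\mu F_{\mu\nu}=0\quad\mbox{in }\R^{1+4}.
\]
For every $k\ge2$ we construct a smooth solution, with energy arbitrarily close to $k$ times that of the ground state, which decomposes into radiation and one instanton of charge $k$ along one sequence of times, and into radiation and $k$ decoupled instantons of charge one along another. Thus neither the shapes nor the number of the solitons is determined by the solution. Soliton resolution with fixed profiles fails for this equation, even if each profile may move in its conformal class. The construction uses a slowly decaying Maxwell wave to prescribe the size parameter of a 't Hooft multi-instanton.
\end{abstract}
\maketitle

\section{Introduction and main results}

Consider the hyperbolic Yang--Mills equation
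\begin{equation}\label{YM}
D^\mu F_{\mu\nu}=0\quad\mbox{in }\R^{1+4},
\end{equation}
where $A$ is an $\mathfrak{su}(2)$-valued one-form, $D_\mu=\pp_\mu+[A_\mu,\cdot]$, $F_{\mu\nu}=\pp_\mu A_\nu-\pp_\nu A_\mu+[A_\mu,A_\nu]$, and the metric is $\mathrm{diag}(-1,1,1,1,1)$. We fix an orthonormal basis $e_1,e_2,e_3$ of $\mathfrak{su}(2)$ with $[e_a,e_b]=\epsilon_{abc}e_c$. The energy
\[
\cE(A)=\int_{\R^4}|F|^2dx,\qquad |F|^2=\sum_{\mu<\nu}|F_{\mu\nu}|^2,
\]
is conserved and invariant under scaling.

\medskip

The solitons of \eqref{YM} are the Lorentz transforms of the nontrivial static solutions of finite energy. Among the static solutions, the instantons minimize the energy in their topological class. Those of charge $k\ge1$ have energy $k\cE_0$, where $\cE_0$ is the energy of the BPST instanton \cite{BPST}, and depend on $8k-3$ parameters \cite{AHS}. Some of them are explicit. Identify $\R^4$ with the quaternions, and let $J_1,J_2,J_3$ be the left multiplications by the three imaginary units. Given distinct points $\xi_1,\dots,\xi_k\in\R^4$ and $\rho_1,\dots,\rho_k>0$, set
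\begin{equation}\label{tHooft}
Q[\varphi]=\sum_{a=1}^3(J_a\pp\ln\varphi)\,e_a,\qquad
V=\sum_{l=1}^k\frac{\rho_l^2}{|x-\xi_l|^2},\qquad
Q_\lambda=Q[1+\lambda^2V]\quad(\lambda>0),
\end{equation}
where $\pp$ is the gradient in $x$. The singularities at the $\xi_l$ are removed by a change of gauge. We use the following classical facts from Jackiw--Nohl--Rebbi \cite{JNR}: the 't Hooft instanton $Q_\lambda$ has charge $k$, the instanton $Q[V]$ has charge $k-1$, and $Q[1+|x|^{-2}]$ is the BPST instanton. For $k\ge2$, changing $\lambda$ is not a symmetry of \eqref{YM}, because the points $\xi_l$ stay fixed.

\medskip

Global well-posedness of \eqref{YM} for small energy is due to Krieger and Tataru \cite{KT}. Oh and Tataru \cite{OT} proved the threshold conjecture, and showed that every finite energy solution either scatters or bubbles off a soliton along some sequence of times. Much more is known under equivariant symmetry. Finite time blow-up was constructed in \cite{KST,RR}, and Pillai \cite{Pillai} constructed global solutions consisting of radiation and one soliton whose scale converges. Jia and Kenig \cite{JK} obtained a decomposition into solitons and radiation along a sequence of times. Jendrej and Lawrie \cite[Theorem 1 and Remark 1.3]{JL} proved it for all large times, with a fixed number of solitons.

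\medskip

The soliton resolution conjecture predicts the same picture without symmetry, with one list of solitons serving for every sequence of times; see \cite[Conjecture 5.5]{DKM} for the scalar critical wave equation. For \eqref{YM} we work with a weak and gauge invariant formulation. For $\Phi\in L^2(\R^4)$ let $\Phi_{y,r}(x)=r^{-2}\Phi((x-y)/r)$. We say that $A$ \emph{resolves along $t_n\to\infty$ with profiles} $\Phi^1,\dots,\Phi^N\in L^2\setminus\{0\}$ if, for some $\gamma\in(0,1)$,
\begin{equation}\label{resolve}
\Big\|\mathbf 1_{|x|<\gamma t_n}|F(t_n)|-\sum_{j=1}^N\Phi^j_{y^j_n,r^j_n}\Big\|_{L^2}\to0,
\end{equation}
where the frames $(y_n^j,r_n^j)$ are pairwise orthogonal, that is,
\[
\frac{r_n^i}{r_n^j}+\frac{r_n^j}{r_n^i}+\frac{|y_n^i-y_n^j|}{r_n^i}\to\infty\qquad(i\ne j).
\]
Suppose that, in some gauges, $F(t_n)$ is the sum of the curvatures of $N$ decoupled solitons, of radiation whose energy leaves every cone $|x|<\gamma t$, and of an error tending to zero in $L^2$. Then \eqref{resolve} holds for $\gamma$ larger than all the speeds, and $\Phi^j$ is the norm of the curvature of the $j$-th soliton. So the conjecture implies the following statement.

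\smallskip
\noindent\textbf{(SR)} \emph{A forward global solution of finite energy resolves with the same list of profiles along all sequences $t_n\to\infty$.}

\medskip

Bubbles that depend on the sequence of times were constructed, for specially designed targets, by Topping \cite{Topping} for the harmonic map flow and by Engelstein and Mendelson \cite{EM} for wave maps. The work closest to ours is that of Chen, Holmer and Shen \cite{CHS3,CHS5}, who disproved the fixed-profile conjecture for the scalar critical wave equation in dimensions three and five. In their examples the quadratic effect of wave packets moves a single sign-changing soliton within its conformal class. They proposed a corrected conjecture, in which the number of solitons, their velocities and their conformal classes are fixed. In \cite{CHSconf} they showed that in dimension three it is equivalent to the isolation of the conformal orbits of steady states, which they state as a conjecture.

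\medskip

Here we disprove (SR), and also the analogue for \eqref{YM} of the corrected conjecture. The solitons involved are energy minimizers, and even their number depends on the sequence. The following conventions are in force throughout.

\medskip
\noindent\textbf{Notations:}
\begin{itemize}
\item Indices $\mu,\nu$ run over $0,\dots,4$ and spatial indices $i,j$ over $1,\dots,4$. Spatial one-forms are identified with vector fields. We write $\ell=\ln t$ and $\jx=(1+|x|^2)^{1/2}$. A dot denotes $\pp_t$, and $\|\cdot\|$ is the $L^2(\R^4)$ norm.
\item The constants in $\lesssim$ and $O(\cdot)$ may depend on the data of Theorem \ref{main} and on the number of derivatives taken, but not on $t$ or $t_0$. An \emph{absolute} constant depends on none of these. By $o(1)$ we mean a quantity that tends to $0$ as $t_0\to\infty$, uniformly in $t\ge t_0$.
\item A bound containing $\ell^{c+}$ holds with $\ell^{c+\varepsilon}$ for every $\varepsilon>0$.
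\item $\eta$ is a fixed smooth radial function with values in $[0,1]$, equal to $1$ on the unit ball and to $0$ outside the ball of radius $2$. We put $\eta_t(x)=\eta(4x/t)$.
\end{itemize}

Our main result says that the parameter $\lambda$ can be made to follow any slow motion.

\begin{theorem}\label{main}
Fix $k\ge1$ and $\xi_l,\rho_l$ as in \eqref{tHooft}. There is a function $K(t)\to\infty$ with the following property. Let $\delta>0$, and let $\lambda$ be a smooth positive function such that, for all large $t$,
\begin{equation}\label{slow}
K(t)^{-1}\le\lambda(t)\le K(t),\qquad
\Big|\frac{d^j}{dt^j}\ln\lambda(t)\Big|\le\frac{C_j}{t^j\ln t}\quad(j\ge1).
\end{equation}
Then for $t_0$ large there are a smooth solution $A$ of \eqref{YM} on $[t_0,\infty)\times\R^4$ and a real one-form $m$ solving the free Maxwell equations, with $\|dm(t)\|\le\delta$, such that
\begin{equation}\label{asymp}
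\big\|F[A](t)-F[Q_{\lambda(t)}]-dm(t)\,e_3\big\|_{L^2\cap L^\infty}\lesssim t^{-1}.
\end{equation}
Here $F[Q_\lambda]$ is the curvature of the static solution $Q_\lambda$, and the gauge of \eqref{tHooft} is used away from the points $\xi_l$. Moreover, $|\cE(A)^{1/2}-(k\cE_0)^{1/2}|\le\delta$ and, for every $\gamma<1$,
\begin{equation}\label{disperse}
\|dm(t)\|_{L^\infty}\lesssim t^{-1},\qquad \|dm(t)\|_{L^2(|x|<\gamma t)}\lesssim(\ln t)^{-1}.
\end{equation}
\end{theorem}

\begin{remark}\leavevmode
\begin{itemize}
\item The function $K$ is not explicit. The first condition in \eqref{slow} is automatic if $\lambda$ stays in a compact subset of $(0,\infty)$.
\item If $\lambda(t)\to0$ slowly, the solution blows up in infinite time at the $k$ prescribed points $\xi_l$, with scales $\rho_l\lambda(t)$.
\item The slow spatial decay of $dm$ is essential to the construction. We make no claim about data with rapidly decaying curvature.
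\end{itemize}
\end{remark}

The profiles along a given sequence are unique up to order, translation and dilation (Lemma \ref{unique}). Oscillating choices of $\lambda$ therefore give the announced counterexamples.

\begin{corollary}\label{cor}
Let $k\ge2$ and $\varepsilon>0$. There are smooth forward global solutions of \eqref{YM} with energy less than $k\cE_0+\varepsilon$ of each of the following kinds.
\begin{enumerate}
\item[(a)] For every $\lambda>0$ the solution resolves along some sequence with the single profile $|F[Q_\lambda]|$. Along another sequence it resolves into $k$ BPST instantons centered at $\xi_1,\dots,\xi_k$. Along a further sequence it resolves into two nested instantons of charges $k-1$ and $1$.
\item[(b)] The curvature is bounded, and the solution resolves with a single profile along each of two sequences, but the two profiles are not conformally equivalent.
\end{enumerate}
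In particular, {\rm(SR)} is false.
\end{corollary}

The level $2\cE_0$ is the lowest at which a second soliton or a second static shape is available. Indeed, a nontrivial static solution of smaller energy is the BPST instanton or its mirror image, up to symmetries \cite{GKS,OT}. Since the Lie algebra of every compact connected non-abelian group contains $\mathfrak{su}(2)$, (SR) fails for all such gauge groups.

\medskip

The proof balances the zero mode $\pp_\lambda Q_\lambda$ against the value at the origin of a slowly decaying linear wave. Balances of this kind govern the scale of a single bubble in \cite{GNT,LWZZ,Pillai}, and choosing the wave from a prescribed $\lambda$ follows \cite{Pillai}. We also use the standard factorization of the linearized operator \cite{AHS}, which underlies the study of slowly moving gauge solitons \cite{Stuart}, and the covariantly harmonic section known from dyonic instantons \cite{LT,ETZ}. Two features allow us to dispense with symmetry. The radiation takes values in one fixed direction of $\mathfrak{su}(2)$, so it solves \eqref{YM} exactly. Also, every term that is too large for a direct energy estimate lies in the range of one factor of the linearized operator, and can be absorbed into the energy.

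Sections \ref{s2} and \ref{s3} build the approximate solution, Sections \ref{s4}--\ref{s6} correct it to an exact one, and Section \ref{s7} deduces Theorem \ref{main} and Corollary \ref{cor}.

\section{Approximate solutions and the gauge-fixed system}\label{s2}

The matrices $J_a$ are antisymmetric and satisfy $J_aJ_b=-\delta_{ab}+\epsilon_{abc}J_c$. As two-forms they are an orthogonal basis of one eigenspace of the Hodge star. For a connection on $\R^4$ put $F_a^+=\frac12(J_a)_{ij}F_{ij}$. The projection of $F$ to that eigenspace is $\frac12\sum_aF_a^+J_a$, so the Bianchi identity gives
\begin{equation}\label{bog}
D_iF_{ij}=-\sum_a(J_aDF_a^+)_j .
\end{equation}
Write $Q=Q_\lambda$, $\varphi=1+\lambda^2V$, $\nabla=\pp+[Q,\cdot]$ and $\Delta_Q=\nabla_i\nabla_i$. With $J_0=I$, define for $\mathfrak{su}(2)$-valued one-forms $u$
\[
\cD u=(\cD_bu)_{b=0}^3,\qquad \cD_bu=\nabla_j(J_bu)_j,\qquad
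\mbox{so that}\quad \cD^*\zeta=-\nabla\zeta_0+\sum_{a=1}^3J_a\nabla\zeta_a .
\]
Finally, set
\[
n=\frac{e_3}{\varphi},\qquad Z=\lambda\pp_\lambda Q,\qquad
\Theta=\frac{2(\varphi-1)}{\varphi^2}\,(0,e_1,e_2,e_3).
\]

\begin{lemma}\label{algebra}
There is an $SU(2)$ bundle over $\R^4$, independent of $\lambda$ and trivialized away from the $\xi_l$, on which $Q$, $e_a/\varphi$ and $\Theta$ are smooth in $(x,\lambda)$. We have $F_a^+[Q]=0$ and
\begin{gather}
\cD\cD^*=-\Delta_Q,\qquad (Lu)_j:=(\cD^*\cD u)_j=-\Delta_Qu_j-2[u_i,F_{ij}[Q]],\label{weitz}\\
Z=-2J_3\nabla n,\qquad \cD Z=0,\qquad \lambda^2\pp_\lambda^2Q=\cD^*\Theta.\label{ident}
\end{gather}
\end{lemma}

\begin{proof}
Let $w=\pp\ln\varphi$, and identify $e_a$ with one half of the $a$-th imaginary quaternion unit. Then $Q=\frac12\im(dx\,\bar w)$. Near $\xi_l$ put $y=x-\xi_l$ and write $\varphi=|y|^{-2}\Omega$, where $\Omega=\lambda^2\rho_l^2+|y|^2h$ with $h$ smooth and positive. For $O=y/|y|$ we have $dO\,O^{-1}=\im(dy\,\bar y)/|y|^2$, and hence
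\[
O^{-1}QO+O^{-1}dO=\frac{\im\big(\bar y\,dy\,(2h+\overline{\pp h}\,y)\big)}{2\Omega},\qquad
O^{-1}\frac{e_a}{\varphi}O=\frac{\bar ye_ay}{\Omega}.
\]
Both are smooth, as is $1/\varphi$, and $O$ does not depend on $\lambda$. This defines the bundle. Next,
\[
F_b^+[Q]=\dv(J_bQ)+\tfrac12[Q_j,(J_bQ)_j]=-(\dv w+|w|^2)e_b=-\frac{\Delta\varphi}{\varphi}e_b=0 .
\]
For $b\ne c$ the matrix $J_bJ_c^T$ is one of the $\pm J_a$, and $(J_a)_{ij}\nabla_i\nabla_j=[F_a^+,\cdot]=0$. This gives the first identity in \eqref{weitz}. The second follows by linearizing \eqref{bog} at $Q$.

Since $\lambda\pp_\lambda\varphi=2(\varphi-1)$, differentiating $Q=\lambda^2\varphi^{-1}\sum_a(J_a\pp V)e_a$ yields
\[
Z=2\varphi^{-1}Q,\qquad \lambda^2\pp_\lambda^2Q=(8\varphi^{-2}-6\varphi^{-1})Q .
\]
From $\varphi\nabla n=-w\,e_3+J_2w\,e_1-J_1w\,e_2$ we get $J_3\nabla n=-Q/\varphi$. By cyclic symmetry, $J_a\nabla(e_a/\varphi)=-Q/\varphi$ for each $a$. Hence, for any function $H=H(\varphi)$,
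\[
\cD^*\big(H\varphi^{-1}(0,e_1,e_2,e_3)\big)=(H'-3H/\varphi)Q ,
\]
and $H=2-2/\varphi$ gives the last identity in \eqref{ident}. Differentiating $F_a^+[Q]=0$ in $\lambda$ gives $\cD_aZ=0$. Finally $\cD_0Z=0$, because $Z=-2\sum_aJ_a\pp(\varphi^{-1})e_a$ is divergence free and $[Q_j,Z_j]=0$.
\end{proof}

For large $|x|$ we have
\begin{equation}\label{far}
Q=-2\lambda^2\Big(\sum_l\rho_l^2\Big)\sum_a\frac{J_ax}{|x|^4}e_a+O(|x|^{-4}),\qquad |n-e_3|+|\Theta|=O(|x|^{-2}).
\end{equation}
These expansions are locally uniform in $\lambda$ and can be differentiated in $\lambda$ and $x$, each $x$-derivative gaining a factor $|x|^{-1}$.

From now on $\lambda=\lambda(t)$ satisfies \eqref{slow}. The next lemma, proved in Appendix \ref{appA}, supplies the radiation.

\begin{lemma}\label{radiation}
There is a smooth radial solution $\psi$ of $\pp_t^2\psi=\Delta\psi$ on $\R^{1+4}$ such that $m=J_3\pp\psi$ and $g=-\Delta\psi$ satisfy
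\begin{equation}\label{m-energy}
\|\pp_{t,x}m(t)\|\le\delta/2,\qquad \|\pp_x^j\pp_{t,x}m(t)\|\lesssim1\quad(j\ge1),
\end{equation}
and, for large $t$, every multi-index $\beta$ and every $\gamma<1$,
\begin{gather}
\|\pp_{t,x}^\beta m(t)\|_{L^\infty}\lesssim t^{-1}\ell^{-1},\qquad
|\pp^\beta_{t,x}m|\lesssim t^{-1-|\beta|}\ell^{-1}\quad\mbox{for }|x|\le\gamma t,\label{m-point}\\
g(t,0)=2\ddot\lambda/\lambda .\label{balance}
\end{gather}
\end{lemma}

Note that $m(t,0)=0$ and $\dv m=0$. With $m_0=0$, the one-form $m$ solves the Maxwell equations. The approximate solution is $Q_{\lambda(t)}+R$, where
\[
R=m\,\tilde n,\qquad \tilde n=\eta_tn+(1-\eta_t)e_3,\qquad |\tilde n|\le1 .
\]
Here $t_0$ is so large that $\eta_t=1$ near the $\xi_l$, and both $Q$ and $R$ have zero time component.

We seek $A=Q_{\lambda(t)}+u$. Put $\nabla_0=\pp_t$ and $\chi=\nabla^\mu u_\mu$. In place of \eqref{YM} we first solve the gauge-fixed equation
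\begin{equation}\label{fixed}
D^\mu F_{\mu\nu}+D_\nu\chi=0 .
\end{equation}
For $u=(u_0,\underline u)$, with $\underline u$ the spatial part, let
\[
\DD u=(\nabla u_0,\cD\underline u),\qquad \LL=\DD^*\DD=(-\Delta_Q,L).
\]
A symbol $\nabla$ without index always denotes spatial derivatives. The space-time connection $Q_{\lambda(t)}$ has electric field $\dot Q=(\dot\lambda/\lambda)Z$, and $\nabla_j\dot Q_j=0$ by \eqref{ident}. Expanding \eqref{fixed} and using \eqref{weitz}, we obtain
\begin{equation}\label{ueq}
\ddot u+\LL u+\ddot Q=\cG[u]:=\mathcal Cu+\cN(u,u)+\cN_3(u),
\end{equation}
where
\begin{gather*}
(\mathcal Cu)_0=-2[u_i,\dot Q_i],\qquad(\mathcal Cu)_j=-2[u_0,\dot Q_j],\\
\cN(u,u')_\nu=[u^\mu,2\nabla_\mu u'_\nu-\nabla_\nu u'_\mu],\qquad
\cN_3(u)_\nu=[u^\mu,[u_\mu,u_\nu]].
\end{gather*}
With $u=R+v$, the task splits into two parts.

\smallskip
\noindent\textbf{The wave system:}
\begin{equation}\label{veq}
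\ddot v+\LL v=E+\cG[R+v]-\cG[R],\qquad E:=\cG[R]-\ddot R-LR-\ddot Q .
\end{equation}
\textbf{The gauge condition:}
\begin{equation}\label{gauge}
\chi=\nabla^\mu(R+v)_\mu=0 .
\end{equation}

\section{Analysis of the zero modes and of the error}\label{s3}

The Sobolev spaces $H^s$ of sections are defined with the fixed connection $Q_\lambda|_{\lambda=1}$. By Kato's inequality, the Hardy and Sobolev inequalities
\[
\||x|^{-1}u\|+\|u\|_{L^4}\le C\|\nabla u\|
\]
hold for every connection with an absolute constant. The following lemma is proved in Appendix \ref{appB}.

\begin{lemma}\label{kernel}
The kernel of $\cD$ in $\dot H^1$ has a basis $Z_1,\dots,Z_d$ which is smooth in $(x,\lambda)$ and orthonormal in $L^2(\jx^{-4}dx)$. The following hold with constants that are locally bounded in $\lambda\in(0,\infty)$.
\begin{enumerate}
\item[(i)] $|\nabla^j\pp_\lambda^iZ_\kappa|\le C\jx^{-3-j}$ for all $i,j\ge0$.
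\item[(ii)] If $u\in H^{j+1}$ is $L^2$-orthogonal to every $W_\kappa:=\jx^{-4}Z_\kappa$, then $\|\nabla u\|_{H^j}\le C\|\cD u\|_{H^j}$.
\item[(iii)] There are one-forms $Y_\kappa$, smooth in $\lambda$ with values in every $H^j$, such that $\nabla^*Y_\kappa=-2[(Z_\kappa)_i,(Z)_i]$.
\end{enumerate}
\end{lemma}

We now choose $K$. The proof uses countably many constants $C_1(\lambda),C_2(\lambda),\dots$ that are determined by the family $Q_\lambda$ alone. They come from \eqref{far}, from Lemmas \ref{algebra} and \ref{kernel}, from elliptic estimates, and from the comparison of Sobolev norms for different $\lambda$. Each is locally bounded on $(0,\infty)$. Let $K(t)$ tend to infinity so slowly that, for large $t$,
\[
C_j(\lambda)\le\ln\ln t\quad\mbox{whenever } j\le K(t)\mbox{ and }K(t)^{-1}\le\lambda\le K(t).
\]
Under \eqref{slow}, any finite product of these constants is then $O(\ell^{0+})$.

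Let $s\ge4$ be an even integer. Sources will be written as $f+\DD^*q$, with $f\in C_tH^s$ and $q\in C_tH^{s+1}\cap C^1_tH^s$. We measure them by
\[
[f,q]_j=\|f\|_{H^j}+\|\dot q\|_{H^j}+t^{-1}\|q\|_{H^{j+1}},\qquad
\|(f,q)\|_*=\sup_{t\ge t_0}t^3\big(\ell^{2/5}[f,q]_0+\ell^{3/8}[f,q]_s\big).
\]
Thus $q$ may be larger than $f$ by a factor $t$, provided it varies slowly.

\begin{lemma}\label{error}
We have $E=f_E+\DD^*q_E$ with $[f_E,q_E]_s\lesssim t^{-3}\ell^{-1/2+}$. In particular, $\|(f_E,q_E)\|_*=o(1)$.
\end{lemma}

\begin{proof}
Write $\mathcal P=\pp_t^2+L$. Since $\dv(J_bm)=\delta_{b3}\,g$,
\[
\cD(mn)=(0,0,0,gn)+(J_bm\cdot\nabla n)_{b=0}^3 .
\]
We have $\ddot m=-J_3\pp g$ and, by \eqref{ident},
\[
\cD^*(0,0,0,gn)=(J_3\pp g)\,n-\tfrac12gZ,\qquad
\ddot Q=(\ddot\lambda/\lambda)Z+(\dot\lambda/\lambda)^2\cD^*\Theta .
\]
Together with \eqref{balance}, this gives the exact identity
\begin{equation}\label{key}
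\mathcal P(mn)+\ddot Q=\cD^*q_1+\tfrac12\big(g(t,0)-g\big)Z+2\dot m\dot n+m\ddot n,
\end{equation}
where $q_1=(J_bm\cdot\nabla n)_b+(\dot\lambda/\lambda)^2\Theta$. We decompose
\[
\mathcal PR+\ddot Q=\eta_t\big(\mathcal P(mn)+\ddot Q\big)+(1-\eta_t)\big(\mathcal P(me_3)+\ddot Q\big)+[\mathcal P,\eta_t]\big(m(n-e_3)\big),
\]
and take $q_E=(0,-\eta_tq_1)$. All pointwise bounds below hold for the spatial derivatives as well.

Let $|x|\le t/2$. By \eqref{m-point} and $m(t,0)=0$,
\[
|m|+t|\dot m|+t|g-g(t,0)|\lesssim\jx t^{-2}\ell^{-1}.
\]
Also $|\dot n|+t|\ddot n|\lesssim\jx^{-2}t^{-1}\ell^{-1+}$. Hence $|q_1|+t|\dot q_1|\lesssim\jx^{-2}t^{-2}\ell^{-1+}$, and the last three terms of \eqref{key} are $O(\jx^{-2}t^{-3}\ell^{-1+})$. The commutators $[\cD^*,\eta_t]q_1$ and $[\mathcal P,\eta_t](m(n-e_3))$ are supported in $t/4\le|x|\le t/2$ and obey the same bound.

Let $|x|\ge t/4$. Since $\ddot m=\Delta m$,
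\[
\mathcal P(me_3)=-2\pp_im\,[Q_i,e_3]+O(t^{-1}\ell^{-1+}|x|^{-4}).
\]
As $\psi$ is radial, $(J_ax\cdot\pp)m=J_3J_a\pp\psi$, which has the size of $m$. So by \eqref{far} and \eqref{m-point} the first term is $O(t^{-1}\ell^{-1+}|x|^{-4})$ too. Moreover, $\ddot Q=O(t^{-2}\ell^{-1+}|x|^{-3})$.

All components of $R$ and $\dot R$ are parallel to $e_3$. Hence $\cN_3(R)=0$, and $\cN(R,R)$ consists of terms $m_im_j[\tilde n,\nabla\tilde n]$. Using $|m|\lesssim t^{-2}\ell^{-1}\min(\jx,t)$, we get
\[
|\cG[R]|\lesssim t^{-3}\ell^{-2+}\jx^{-3}\min(\jx,t).
\]
Altogether $|f_E|\lesssim t^{-3}\ell^{-1+}\jx^{-3}\min(\jx,t)$. The function $\jx^{-3}\min(\jx,t)$ has $L^2$ norm $O(\ell^{1/2})$, and the lemma follows.
\end{proof}

The correction $v$ will lie in the Banach space of all $v\in C_tH^{s+1}\cap C_t^1H^s$ for which
\[
\|v\|_\sharp=\sup_{t\ge t_0}t^2\Big(\ell^{2/5}\|\DD v\|+\ell^{1/3}\big(\|\dot v\|_{H^s}+\|\DD v\|_{H^s}+t^{-1}\|v\|_{H^{s+1}}\big)\Big)
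\]
is finite. Regarding the $Z_\kappa$ as space-time forms with zero time component, we split
\[
v=z+v^\perp,\qquad z=\sum_\kappa\alpha_\kappa Z_\kappa,\qquad\alpha_\kappa=\langle v,W_\kappa\rangle_{L^2}.
\]
Then $\DD v^\perp=\DD v$, and Lemma \ref{kernel} gives
\begin{equation}\label{coercive}
\|\nabla v^\perp\|_{H^j}\lesssim\ell^{0+}\|\DD v\|_{H^j}.
\end{equation}

\section{Solving the linear problem}\label{s4}

\begin{proposition}\label{linear}
Let $t_0$ be large, depending on $s$. If $\|(f,q)\|_*<\infty$, then
\[
\ddot v+\LL v=f+\DD^*q
\]
has exactly one solution $v=\mathcal T(f,q)$ with $\|v\|_\sharp<\infty$. It satisfies $\|v\|_\sharp\le C_0\|(f,q)\|_*$ with an absolute constant $C_0$.
\end{proposition}

\begin{proof}
For a solution $v$, set
\[
p=\dot v-\sum\alpha_\kappa\dot Z_\kappa=\pp_tv^\perp+\sum\dot\alpha_\kappa Z_\kappa,\qquad G=\DD v-q,\qquad U=(p,G).
\]
Since $\DD Z_\kappa=0$,
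\begin{equation}\label{system}
\dot p=-\DD^*G+f-\sum(\dot\alpha_\kappa\dot Z_\kappa+\alpha_\kappa\ddot Z_\kappa),\qquad
\dot G=\DD p+\dot\DD v^\perp-\dot q .
\end{equation}
Here $\dot\DD$ is an operator of order zero with coefficients $\dot Q$. By \eqref{slow} and Lemma \ref{kernel},
\[
|\dot Q|+|\dot Z_\kappa|+t|\ddot Z_\kappa|\lesssim t^{-1}\ell^{-1+}\jx^{-3},
\]
and likewise for the spatial derivatives. Differentiating $\langle v^\perp,W_\kappa\rangle=0$ gives $\dot\alpha_\kappa=\langle p,W_\kappa\rangle+\langle v^\perp,\dot W_\kappa\rangle$. So by \eqref{coercive} and Hardy's inequality,
\begin{equation}\label{alpha}
|\dot\alpha|\lesssim\ell^{0+}(\|U\|+\|q\|).
\end{equation}

The main part $(p,G)\mapsto(-\DD^*G,\DD p)$ of \eqref{system} is skew-adjoint. Let $\LL'=(L,-\Delta_Q)$ act on the target of $\DD$. By \eqref{weitz} and $\nabla u_0=-\cD^*(u_0,0,0,0)$, we have $\LL'\DD=\DD\LL$. Hence the elliptic operator $\mathbb M=(1+\LL,1+\LL')\ge1$ commutes with the main part. Put $|U|_j=\|\mathbb M^{j/2}U\|$ for $j\in\{0,s\}$. This norm is equivalent to $\|U\|_{H^j}$ up to factors $\ell^{0+}$, and $\|[\pp_t,\mathbb M^{j/2}]U\|\lesssim t^{-1}\ell^{-1+}|U|_j$. The energy inequality for \eqref{system}, together with \eqref{coercive}, gives
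\begin{equation}\label{energy}
\Big|\frac d{dt}|U|_j\Big|\le\Lambda_j[f,q]_j+O(t^{-1}\ell^{-1+})\big(|U|_j+t[f,q]_j+t^{-1}|\alpha|\big),
\end{equation}
where $\Lambda_0=1$ and $1\le\Lambda_s\lesssim\ell^{0+}$.

Let $\omega$ be one of the weights $t^{-3/2}$, $t^{-2}\ell^{-2/5}$, $t^{-2}\ell^{-7/20}$. Suppose that
\[
\alpha(t)\to0,\qquad N:=\sup_{t\ge t_0}|U|_j/\omega<\infty,\qquad \Lambda_jt[f,q]_j\le M\omega .
\]
Integrating \eqref{alpha} from infinity gives $t^{-1}|\alpha|\lesssim(N+M)\ell^{0+}\omega$. Now integrate \eqref{energy} from infinity, using $\int_t^\infty\omega(\tau)\tau^{-1}d\tau\le\omega(t)$. We find $N\le M+o(1)(N+M)$, and therefore
\begin{equation}\label{apriori}
N\le2M .
\end{equation}
Uniqueness is the case $j=0$, $\omega=t^{-3/2}$, $M=0$.

For existence, assume first that $(f,q)$ vanishes for large $t$ and has norm one, and let $v$ be the solution that vanishes for large $t$. By \eqref{apriori} with $j=0$ and the second weight, $\|\DD v\|\le\|G\|+\|q\|\le3t^{-2}\ell^{-2/5}$. Since $\frac7{20}<\frac38$, we may also use $j=s$, the third weight and $M=1$. As $\dot v=p+\sum\alpha_\kappa\dot Z_\kappa$, this gives
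\[
\|\dot v\|_{H^s}+\|\DD v\|_{H^s}\lesssim t^{-2}\ell^{-7/20+}.
\]
Integration in time and the ellipticity of $\DD$ give the same bound for $t^{-1}\|v\|_{H^{s+1}}$. Since $\frac13<\frac7{20}$, we conclude that $\|v\|_\sharp\le4$ for $t_0$ large.

In general, multiply $(f,q)$ by $\eta(t/T)$. This increases the norm by at most an absolute factor. A weak-$*$ limit of the corresponding solutions as $T\to\infty$ solves the equation and obeys the same bound. It is continuous in time by the standard theory of linear wave equations.
\end{proof}

\section{Solving the nonlinear problem}\label{s5}

Near the light cone the radiation has a fixed amount of energy, so we cannot afford the factor $\ell^{0+}$ of \eqref{coercive} there. The next lemma removes it.

\begin{lemma}\label{exterior}
For every connection, every section $u\in H^1$ and every radial function $h$,
\begin{equation}\label{trace}
\|hu\|_{L^2(|x|>t/4)}\le Ct^{-1}\|h\|\,\|\nabla u\|_{L^2(|x|>t/4)}
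\end{equation}
with an absolute constant $C$. Moreover, for $t_0$ large,
\begin{equation}\label{extco}
\|\nabla v^\perp\|_{L^2(|x|>t/4)}\le2\|\DD v\|.
\end{equation}
\end{lemma}

\begin{proof}
Integration along rays and the inequalities of Kato and Cauchy--Schwarz give
\[
\int_{S^3}|u(r\theta)|^2d\theta\le\frac1{2r^2}\|\nabla u\|^2_{L^2(|x|>r)}.
\]
Multiplying by $h(r)^2r^3$ and integrating over $r>t/4$ proves \eqref{trace}.

Let $\vartheta=0$ for $|x|\le\sqrt t$, $\vartheta=1$ for $|x|\ge t/4$, and let $\vartheta$ be affine in $\ln|x|$ in between. Then $|\pp\vartheta|\lesssim(\ell|x|)^{-1}$, and $|F[Q]|\lesssim t^{-1}\ell^{0+}|x|^{-2}$ on the support of $\vartheta$. By \eqref{weitz}, Hardy's inequality and \eqref{coercive},
\[
\|\nabla(\vartheta v^\perp)\|\le\|\DD(\vartheta v^\perp)\|+C\big\||F[Q]|^{1/2}\vartheta v^\perp\big\|
\le\big(1+O(\ell^{-1+})\big)\|\DD v\|.\qedhere
\]
\end{proof}

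In Theorem \ref{main} we may assume that $\delta$ is smaller than any given absolute constant.

\begin{proposition}\label{nonlinear}
If $\delta$ is below an absolute constant and $t_0$ is large, then \eqref{veq} has a smooth solution with $\|v\|_\sharp\le1$ for $s=4$.
\end{proposition}

\begin{proof}
Fix an even $s\ge4$ and let $\|v\|_\sharp\le1$. By \eqref{coercive} and the definition of $\alpha$,
\begin{equation}\label{size}
t^{-1}\big(|\alpha|+\|v\|_{H^{s+1}}\big)+|\dot\alpha|+\|\dot v\|_{H^s}+\|\nabla v^\perp\|_{H^s}\lesssim t^{-2}\ell^{-1/3+}.
\end{equation}
By \eqref{m-point} and \eqref{far}, for all $j\ge0$,
\begin{equation}\label{Rbound}
\begin{gathered}
|\nabla^jR|\lesssim t^{-2}\ell^{-1+}\min(\jx,t),\\
\nabla_\mu R=(1-\eta_t)(\pp_\mu m)\tilde n+S_\mu,\qquad|\nabla^jS_\mu|\lesssim t^{-2}\ell^{-1+},
\end{gathered}
\end{equation}
and $S_0$ is supported in $|x|\le t/2$. We also use the Sobolev product estimate
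\[
\|uu'\|_{H^s}\lesssim\ell^{0+}\|\nabla u\|_{H^{s-1}}\|u'\|_{H^s}.
\]
We write each term of $\cG[R+v]-\cG[R]$ in the form $f+\DD^*q$. A term is placed in $f$ unless we say otherwise.

\smallskip
\emph{The term $\mathcal Cv$.} We have $\|\mathcal Cv^\perp\|_{H^s}\lesssim t^{-3}\ell^{-4/3+}$. By Lemma \ref{kernel}(iii),
\[
\mathcal Cz=\DD^*q,\qquad q=\frac{\dot\lambda}{\lambda}\sum\alpha_\kappa(Y_\kappa,0),\qquad[0,q]_s\lesssim t^{-3}\ell^{-4/3+}.
\]

\emph{The term $\cN(R,v)$.} It consists of products of $R$ with $\dot v$, $\nabla v^\perp$ and $\nabla z$. In the first two we bound $R$ and its derivatives by $t^{-1}\ell^{-1+}$. In the third we bound them by $\jx t^{-2}\ell^{-1+}$ and use $\jx\nabla Z_\kappa\in H^s$. The $H^s$ norm is $O(t^{-3}\ell^{-4/3+})$.

\smallskip
\emph{The term $\cN(v,v)$.} The products of type $v\dot v$, $v\nabla v^\perp$ and $v^\perp\nabla z$ are $O(t^{-3}\ell^{-2/3+})$ in $H^s$. What remains is the spatial form $[z_i,2\nabla_iz_j-\nabla_jz_i]$. Apply \eqref{bog} to $Q+\varepsilon z$, use $\cD z=0$, and compare the terms of order $\varepsilon^2$. This gives
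\[
[z_i,2\nabla_iz_j-\nabla_jz_i]=(\cD^*\zeta)_j,\qquad\zeta_0=0,\quad\zeta_a=-\tfrac12[z_i,(J_az)_i].
\]
So this term is $\DD^*q$ with $q=(0,\zeta)$, and $[0,q]_s\lesssim t^{-3}\ell^{-2/3+}$ by \eqref{size}.

\smallskip
\emph{The cubic terms.} Each contains a factor $v$, so by \eqref{size} and \eqref{Rbound} it is $O(t^{-3}\ell^{-1+})$ in $H^s$.

\smallskip
\emph{The term $\cN(v,R)$.} The products $vS_\mu$ are $O(t^{-3}\ell^{-4/3+})$ in $H^s$. The products of $z$ with $(1-\eta_t)(\pp_\mu m)\tilde n$ are $O(t^{-4})$ in $H^s$, by \eqref{m-energy} and the decay of $Z_\kappa$. Let $f'$ be the sum of the remaining products, those of $v^\perp$ with $(1-\eta_t)(\pp_\mu m)\tilde n$. The full tensor norms $|\pp_x^j\pp_{t,x}m|$ are radial functions, because $\psi$ is radial and $J_3$ is orthogonal. By Lemma \ref{exterior} and \eqref{m-energy},
\[
\|f'\|\le C'\delta\,t^{-1}\|\DD v\|\le C'\delta\,t^{-3}\ell^{-2/5}
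\]
with an absolute constant $C'$. In a derivative of $f'$, the terms in which $v^\perp$ is not differentiated are treated in the same way. In the other terms we use the $L^\infty$ bound of \eqref{m-point} and \eqref{size}. Hence $\|f'\|_{H^s}\lesssim t^{-3}\ell^{-2/5+}$, and we recall that $\frac25>\frac38$.

\smallskip
We have written $\cG[R+v]-\cG[R]=f[v]+\DD^*q[v]$, where $v\mapsto(f[v],q[v])$ is the sum of a linear, a quadratic and a cubic map. Measured from $\|\cdot\|_\sharp$ to $\|\cdot\|_*$, the linear map has norm at most $C'\delta+o(1)$, and the other two have norm $o(1)$. By polarization, the Lipschitz constant on the unit ball is at most $C'\delta+o(1)$. If $C_0C'\delta\le1/4$ and $t_0$ is large, then by Lemma \ref{error} and Proposition \ref{linear} the map
\[
v\mapsto\mathcal T\big(f_E+f[v],\,q_E+q[v]\big)
\]
is a contraction of the unit ball. Its fixed point solves \eqref{veq}.

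Let $v$ be the solution for $s=4$. The condition on $\delta$ does not involve $s$. So for each larger even $s$ we obtain a solution on some interval $[t_s,\infty)$, and it coincides there with $v$ by uniqueness of the fixed point. System \eqref{veq} is semilinear, and $v$ and its first derivatives are bounded. Therefore the $H^{s+1}\times H^s$ regularity persists on $[t_0,t_s]$. Thus $v$ is smooth in $x$, and by the equation also in $t$.
\end{proof}

\section{Solving the gauge condition}\label{s6}

\begin{proposition}\label{constraint}
If $\delta$ is below an absolute constant and $t_0$ is large, then \eqref{gauge} holds. Consequently $A=Q_{\lambda(t)}+R+v$ solves \eqref{YM}.
\end{proposition}

\begin{proof}
The identity $D^\nu D^\mu F_{\mu\nu}=0$ holds for every connection, so \eqref{fixed} implies $D^\nu D_\nu\chi=0$. For $e(t)=(\sum_\mu\|D_\mu\chi\|^2)^{1/2}$ it follows that
\begin{equation}\label{chi-energy}
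\frac12\frac d{dt}e^2=\langle D_j\chi,[F_{0j},\chi]\rangle .
\end{equation}
Since $\dv m=0$, we have $\chi=-\dot v_0+\cD_0\underline v+m\cdot\nabla\tilde n$. We use \eqref{m-point} and \eqref{size}, and express $\ddot v_0$ by \eqref{veq}. This gives $\|\chi\|_{H^1}+\|\dot\chi\|\lesssim t^{-2}\ell^{0+}$. As $R+v$ is bounded, $te(t)\to0$.

By \eqref{Rbound}, the electric field of $A$ is
\[
F_{0j}=(1-\eta_t)\dot m_j\tilde n+(\dot Q+S_0)_j+\big(\dot v_j-\nabla_jv_0+[v_0,R_j+v_j]\big).
\]
For the first term we apply \eqref{trace} to $\chi$, with the connection $A(t)$. The second term is $O(t^{-1}\ell^{-1+}|x|^{-1})$, and we apply Hardy's inequality. The third is $O(t^{-2})$ in $L^4$, and we apply Sobolev's inequality. Thus, with an absolute constant $C''$,
\[
\Big(\sum_j\|[F_{0j},\chi]\|^2\Big)^{1/2}\le(C''\delta+o(1))\frac{e}{t}\le\frac et .
\]
By \eqref{chi-energy}, $t^2e^2$ is nondecreasing. Since it tends to zero, $e\equiv0$. Then $|\chi(t)|$ is constant in $x$ and belongs to $L^2$, so $\chi=0$.
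\end{proof}

\section{Properties of the solution $A$}\label{s7}

\begin{proof}[Proof of Theorem \ref{main}]
Every bundle over $\R^4$ is trivial, so in a suitable gauge $A$ is a smooth one-form on $[t_0,\infty)\times\R^4$. Since $[R_\mu,R_\nu]=0$, the difference $F[A]-F[Q_{\lambda(t)}]-dm\,\tilde n$ is a sum of terms of the types
\[
\dot Q,\qquad m\nabla_\mu\tilde n,\qquad\nabla_\mu v,\qquad[R,v],\qquad[v,v].
\]
Each is $O(t^{-1})$ in $L^2\cap L^\infty$ by \eqref{slow}, \eqref{m-point} and \eqref{size}. The term $dm\,(\tilde n-e_3)$ is supported in $|x|\le t/2$ and is $O(t^{-2}\jx^{-2})$. This proves \eqref{asymp}. The bounds \eqref{disperse} follow from \eqref{m-point}, and $\|dm\|\le\delta$ follows from \eqref{m-energy}. The statement on $\cE(A)$ follows from the conservation of energy by letting $t\to\infty$ in \eqref{asymp}.
\end{proof}

For the corollary we need the usual uniqueness of profiles.

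\begin{lemma}\label{unique}
Let $\Phi^1,\dots,\Phi^N$ and $\Psi^1,\dots,\Psi^{N'}$ be nonzero elements of $L^2$, and let each family be equipped with pairwise orthogonal frames. If
\[
\Big\|\sum_j\Phi^j_{y_n^j,r_n^j}-\sum_i\Psi^i_{\tilde y_n^i,\tilde r_n^i}\Big\|\to0,
\]
then $N=N'$ and, after reordering, each $\Psi^j$ is a translate and dilate of $\Phi^j$.
\end{lemma}

\begin{proof}
Along a subsequence, any two of the frames are either orthogonal or have convergent relative scale and position. The second alternative is an equivalence relation. A profile viewed in an orthogonal frame tends weakly to zero. In the frame of $\Phi^j$, both sums therefore tend weakly to $\Phi^j\ne0$. So exactly one frame of the second family is equivalent to it, and the corresponding $\Psi^i$ is a translate and dilate of $\Phi^j$. Exchanging the two families gives a bijection.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
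Let $\Gamma_\lambda=|F[Q_\lambda]|$, $B=|F[Q[1+|x|^{-2}]]|$ and $\rho^2=\sum\rho_l^2$. We claim that
\begin{equation}\label{limits}
\lim_{\lambda\to0}\Big\|\Gamma_\lambda-\sum_{l=1}^kB_{\xi_l,\lambda\rho_l}\Big\|=0,\qquad
\lim_{\lambda\to\infty}\big\|\Gamma_\lambda-|F[Q[V]]|-B_{0,\lambda\rho}\big\|=0 .
\end{equation}
The map $\varphi\mapsto Q[\varphi]$ commutes with translations and dilations, and ignores constant factors. As $\lambda\to0$, $\varphi(\xi_l+\lambda\rho_ly)\to1+|y|^{-2}$ in $C^\infty_{\rm loc}(\R^4\setminus\{0\})$. So in the frame $(\xi_l,\lambda\rho_l)$, the function $\Gamma_\lambda$ converges to $B$ almost everywhere, and hence weakly in $L^2$. These frames are orthogonal, and the square of the first norm in \eqref{limits} tends to $k\cE_0-2k\cE_0+k\cE_0=0$. As $\lambda\to\infty$, we have $\lambda^{-2}\varphi\to V$ and $\varphi(\lambda\rho y)\to1+|y|^{-2}$, smoothly away from the poles. The two limits have energies $(k-1)\cE_0$ and $\cE_0$, and the same computation applies.

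By \eqref{asymp} and \eqref{disperse}, the solutions of Theorem \ref{main} satisfy
\begin{equation}\label{density}
\big\|\mathbf 1_{|x|<\gamma t}|F[A](t)|-\Gamma_{\lambda(t)}\big\|\to0\qquad\mbox{for every }\gamma\in(0,1).
\end{equation}
In particular their profiles do not depend on $\gamma$. Their energy is less than $k\cE_0+\varepsilon$ if $\delta$ is small.

(a) Take $\beta\in C_c^\infty(-1,1)$ with $0\le\beta\le1=\beta(0)$, and put
\[
\ln\lambda(t)=\sum_{j\ge1}(-1)^j\,j\,\beta\Big(\frac{\ln\ln t-\sigma_j}{j}\Big).
\]
Here $\sigma_j\to\infty$ so fast that the supports are disjoint and $K\ge e^j$ on the $j$-th one. As a function of $\ln\ln t$, the right side has bounded derivatives of every positive order. Hence \eqref{slow} holds. The function $\lambda$ takes every positive value at arbitrarily large times, and it tends to $0$ and to $\infty$ along suitable sequences. Now (a) follows from \eqref{limits} and \eqref{density}. By Lemma \ref{unique}, no list of profiles, and no single value of $N$, serves for all these sequences. Thus (SR) is false.

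(b) The conformal images of $\Phi$ are the functions $|\det d\mathsf g|^{1/2}\,\Phi\circ\mathsf g$, where $\mathsf g$ is a M\"obius transformation. Translations and dilations act transitively on hyperbolic $5$-space, and a point stabilizer is the compact group $O(5)$. So every conformal image of $\Phi$ is a translate and dilate of an element of a fixed compact subset of $L^2\setminus\{0\}$. Suppose that $\Gamma_{\lambda_n}$ were conformal images of $\Gamma_1$ for some $\lambda_n\to0$. Then a subsequence would have a decomposition with one profile, contradicting \eqref{limits} and Lemma \ref{unique}.

Choose $\lambda_*$ such that $\Gamma_{\lambda_*}$ is not a conformal image of $\Gamma_1$, and let $\ln\lambda(t)=(\ln\lambda_*)\sin^2(\ln\ln t)$. Then \eqref{slow} holds, and the curvature is bounded by \eqref{asymp} and \eqref{disperse}. By \eqref{density}, both $\Gamma_1$ and $\Gamma_{\lambda_*}$ occur as the single profile along a sequence.
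\end{proof}

\appendix

\section{Proof of Lemma \ref{radiation}}\label{appA}

For $T$ large, let $P$ be the \emph{odd} function on $\R$ given for $\tau>0$ by
\[
P(\tau)=-\big(1-\eta(\tau/T)\big)\int_\tau^\infty\frac{2\ddot\lambda(t)}{\lambda(t)}\,dt .
\]
It vanishes for $|\tau|\le T$. By \eqref{slow}, with constants independent of $T$,
\begin{equation}\label{P}
|P^{(j)}(\tau)|\le C_j|\tau|^{-1-j}(\ln|\tau|)^{-1}\qquad(|\tau|\ge T).
\end{equation}
Let $\Pi'=P$, let $d\theta$ be the uniform probability measure on $S^3$, and define
\[
\psi=-\int_{S^3}\Pi(t+x\cdot\theta)\,d\theta .
\]
This is a smooth radial solution of the wave equation, and
\[
m=-J_3\int_{S^3}\theta\,P(t+x\cdot\theta)\,d\theta,\qquad g=\int_{S^3}P'(t+x\cdot\theta)\,d\theta .
\]
Hence \eqref{balance} holds for $t\ge2T$, and the second bound in \eqref{m-point} follows from \eqref{P}.

Let $r=|x|\ge t/2$ and $j=|\beta|$. Each component of $\pp_{t,x}^\beta m$ has the form
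\[
\frac1r\int_{-3r}^{3r}h\Big(\frac{\tau-t}r\Big)P^{(j)}(\tau)\,d\tau ,
\]
where $h(\sigma)$ is $(1-\sigma^2)_+^{1/2}$ times a polynomial whose coefficients are bounded uniformly in $x/r$. In particular, $h$ is H\"older continuous on $\R$ with exponent $\frac12$. The integral of $P^{(j)}$ over $[-3r,3r]$ vanishes for $j=0$, since $P$ is odd, and is $O(r^{-1})$ for $j\ge1$. Subtracting the constant $h(-t/r)$, we obtain
\[
|\pp^\beta_{t,x}m|\lesssim r^{-2}+r^{-3/2}\int_T^{3r}\frac{d\tau}{\tau^{1/2}\ln\tau}\lesssim\frac1{r\ln r}.
\]
This completes the proof of \eqref{m-point}.

For $\sigma>0$ we have $\widehat P(\sigma)=-2i\int_0^\infty P(\tau)\sin(\sigma\tau)\,d\tau$. Split the integral at $\tau_*=\max(T,1/\sigma)$. Below $\tau_*$ use $|\sin(\sigma\tau)|\le\sigma\tau$, and above $\tau_*$ integrate by parts. This gives $|\widehat P(\sigma)|\le C(\sigma\tau_*\ln\tau_*)^{-1}$ with $C$ independent of $T$. Therefore
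\[
\int_0^\infty|\widehat P(\sigma)|^2\frac{d\sigma}\sigma\le\frac C{\ln T}.
\]
Also $\widehat P$ decreases rapidly, because $P^{(j)}\in L^1$ for $j\ge1$. Insert the Fourier inversion formula for $P$ into $m$, and regard $(\sigma,\theta)$ as polar coordinates on $\R^4$. At frequency $\zeta$, the spatial Fourier transform of $\pp_{t,x}m$ is then bounded by $C|\zeta|^{-2}|\widehat P(|\zeta|)|$. By Plancherel's theorem,
\[
\|\pp_x^j\pp_{t,x}m(t)\|^2\le C\int_0^\infty\sigma^{2j}|\widehat P(\sigma)|^2\frac{d\sigma}\sigma .
\]
Fixing $T$ large gives \eqref{m-energy}.\qed

\section{Proof of Lemma \ref{kernel}}\label{appB}

Let $\dot H^1$ be the completion of $C_c^\infty$ in the norm $\|\nabla\cdot\|$. By \eqref{far} and Hardy's inequality, this space does not depend on $\lambda$, and $\cD:\dot H^1\to L^2$ is smooth in $\lambda$. By \eqref{weitz},
\[
\|\nabla u\|^2\le\|\cD u\|^2+C\int\jx^{-4}|u|^2 .
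\]
The embedding of $\dot H^1$ in $L^2(\jx^{-4}dx)$ is compact. Hence $\cD$ has finite dimensional kernel and closed range. If $\zeta\in L^2$ and $\cD^*\zeta=0$, then $\Delta_Q\zeta=0$. Testing with $\eta(x/r)^2\zeta$ and letting $r\to\infty$ gives $\nabla\zeta=0$, so $\zeta=0$. Thus $\cD$ is onto.

It follows that the kernels form a smooth vector bundle over $(0,\infty)$, which has a smooth orthonormal frame $Z_1,\dots,Z_d$. The map $u\mapsto(\cD u,(\langle u,W_\kappa\rangle)_\kappa)$ is an isomorphism from $\dot H^1$ to $L^2\times\R^d$ that depends continuously on $\lambda$. This proves (ii) for $j=0$. The case $j\ge1$ follows by commuting with $\nabla$. The commutators involve only $F[Q]$ and its derivatives, which are $O(\jx^{-4})$.

We prove (i) by induction on $i$. Let $u=\pp_\lambda^iZ_\kappa\in\dot H^1\subset L^4$. For large $|x|$ it solves
\[
\cD_{\rm flat}u=O(|x|^{-3})\,u+O(|x|^{-6}),
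\]
where $\cD_{\rm flat}$ is the operator $\cD$ of the zero connection, and the last term comes from the lower $\lambda$-derivatives. Elliptic estimates on the balls $B(x,|x|/2)$ give $u=O(|x|^{-1})$. The operator $\cD_{\rm flat}$ has no kernel in $L^4$, and its fundamental solution is $O(|x|^{-3})$. Cutting off $u$ to the exterior region and convolving, we get first $u=O(|x|^{-3}\ln|x|)$ and then $u=O(|x|^{-3})$. The same elliptic estimates give the bounds for the derivatives.

For (iii), the section $-2[(Z_\kappa)_i,(Z)_i]$ and all its derivatives are $O(\jx^{-6})$. In particular it lies in $L^{4/3}$. By the Lax--Milgram theorem it equals $-\Delta_Qy_\kappa$ for a unique $y_\kappa\in\dot H^1$, which depends smoothly on $\lambda$. By elliptic regularity, $Y_\kappa=\nabla y_\kappa$ has the stated properties.\qed

\end{document}
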